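\documentclass[10pt,twocolumn,amsmath,amssymb,aps,pra,secnumarabic,%
    nofootinbib]{revtex4-1}
\usepackage{mathptmx,amsthm,tikz}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Poly}{\mathsf{P}}
\newcommand{\Log}{\mathsf{L}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\Vol}{\operatorname{Vol}}

\newcommand{\Thm}[1]{Theorem~\ref{#1}}
\newcommand{\Lem}[1]{Lemma~\ref{#1}}
\newcommand{\Sec}[1]{Section~\ref{#1}}
\newcommand{\Prop}[1]{Proposition~\ref{#1}}
\newcommand{\Fig}[1]{Figure~\ref{#1}}

\begin{document}

\title{Recognizing any knot or 3-manifold is $\mathsf{P}$-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that every problem in polynomial time reduces, in
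logarithmic space, to deciding whether a knot diagram is the unknot, and also
to deciding whether a triangulated 3-manifold is the 3-sphere.  The target can
be replaced by any fixed knot or closed, oriented 3-manifold, such as a lens
space, and we can promise that the only alternative is hyperbolic.  Thus,
unless $\NC = \Poly$, no invariant with a fast parallel algorithm can single
out even one knot or one 3-manifold.  The proof encodes a Boolean circuit as a
system of slip loops that unravels as the circuit is evaluated.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

How hard is it to tell closed 3-manifolds apart?  Kuperberg \cite{K:lens}
showed that a triangulated manifold which is promised to be a lens space can be
named in polynomial time, essentially by evaluating a few determinants.  One
might hope that a better invariant of the same kind would remove the promise,
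or would name hyperbolic manifolds.  In this article, we prove a lower bound
which stands against both hopes.  Recognizing any one 3-manifold is as hard as
an arbitrary polynomial-time computation.

\begin{theorem} Let $Y$ be any closed, connected, oriented 3-manifold.  It is
$\Poly$-hard to decide whether a triangulated 3-manifold $M$ is homeomorphic to
$Y$.  This holds even with the promise that $M$ has the homology of $Y$, and
that $M$ is either homeomorphic to $Y$ or hyperbolic.
\label{th:main} \end{theorem}

\begin{theorem} Let $J$ be any knot in $S^3$, for instance the unknot.  It is
$\Poly$-hard to decide whether a knot diagram represents $J$, even with the
promise that it represents either $J$ or a hyperbolic knot.
\label{th:knot} \end{theorem}

Recall that a problem is \emph{$\Poly$-hard} if every problem in polynomial
time has a many-one reduction to it that runs in logarithmic space
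\cite{GHR:limits}.  Such a problem cannot be solved in logarithmic space unless
$\Log = \Poly$.  It cannot be solved in polylogarithmic time with polynomially
many processors unless $\NC = \Poly$.  Determinants, on the other hand, are in
$\NC$ \cite{Berkowitz:det}.  So unless $\NC = \Poly$, no invariant that is
computed from polynomial-sized determinants, with entries that can be found in
parallel, distinguishes a given knot or manifold from all others.

Taking $Y$ to be $S^3$ or a lens space, we see that 3-sphere recognition and
lens space recognition are $\Poly$-hard.  So are the problems of deciding
whether a closed 3-manifold is hyperbolic, Seifert fibered, or (taking $Y = S^2
\times S^1$) irreducible.  If $Y$ is hyperbolic, then every input in
\Thm{th:main} is hyperbolic.  Thus the hyperbolic counterpart of Kuperberg's
promise problem is $\Poly$-hard too.  The proof shows the same for estimating
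the volume of a hyperbolic 3-manifold within any constant factor.

We know of no earlier hardness result for recognizing a fixed knot or a fixed
3-manifold.  The work on these problems has concerned upper bounds.
Unknottedness is in $\NP \cap \coNP$
\cite{HLP:complexity,K:knottedness,Lackenby:norm}, and recognition of the
3-sphere \cite{Schleimer:sphere,Ivanov:complexity} and of lens spaces
\cite{LS:elliptic} is in $\NP$.  (See \cite{BS:riemann} for a recent account.)
For the general homeomorphism problem, the only lower bound recorded in
\cite{TT:moving} is Lackenby's reduction from graph isomorphism
\cite{Lackenby:hard}.  That reduction stores a graph in a torus decomposition,
so it says nothing about hyperbolic manifolds or a fixed target.  Moreover,
graph isomorphism is not known to be $\Poly$-hard.  Stronger hardness results
are known for questions that involve optimization or counting, such as finding
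a shortest sequence of Reidemeister moves \cite{MRST:unbearable} or counting
homomorphisms to a finite simple group \cite{KS:zombies}.

The idea of our proof is to pull a long finger out of the knot $J$ for each
gate of a Boolean circuit.  The end of each finger is hooked around the fingers
of its inputs.  If a gate is true, then its hook comes loose and its finger can
be withdrawn.  This in turn can loosen any number of later hooks.  The finger
for the output releases all of the others, so the whole knot unravels to $J$ if
the output is true.  The main task is to show that otherwise the knot is
hyperbolic, no matter which fingers remain.

Two ingredients are borrowed.  We build the hooks from products and
commutators, as in links with prescribed Brunnian properties
\cite{Debrunner:zerfall,Kanenobu:brunnian} and picture-hanging puzzles
\cite{DDMMRP:picture}.  A picture-hanging word represents a Boolean formula,
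which can be exponentially longer than a circuit when the circuit is expanded
out.  Withdrawing a finger is what lets us reuse the value of a gate.  We also
use Myers' method of making a knot hyperbolic by running arcs through
sufficiently complicated tangles
\cite{Myers:cobordisms,Myers:excellent,Myers:planes}.

Our results are not superpolynomial lower bounds, and their consequences for
parallel computation depend on the conjecture that $\NC \ne \Poly$.  One cannot
expect $\NP$-hardness for the unknot, since it would imply that $\NP = \coNP$.
A polynomial-time algorithm for any of these recognition problems would
combine with our results to show that the problem is $\Poly$-complete.

\section{Knots that unravel}
\label{s:unravel}

\begin{figure*}[htb]\begin{center}\begin{tikzpicture}[semithick]
\draw (2,.8) .. controls (2,1.2) and (3.8,1) .. (3.8,1.5)
    arc (180:0:.1) -- (4,0);
\fill[white] (2.6,.9) rectangle (3,1.35);
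\foreach \x in {.8,2.7,5.6,7.8}
    {\draw (\x,0) -- (\x,2) (\x+.2,0) -- (\x+.2,2);}
\draw[preaction={draw,white,line width=4pt}]
    (3.8,0) .. controls (3.8,.5) and (2,.4) .. (2,.8);
\draw (4.5,.9) node {hook};
\draw (6.8,1) node {$\cdots$};
\draw (9.4,0) -- (9.4,2) (12,0) -- (12,2);
\draw (9.6,0) arc (180:0:.5);
\draw (10.8,0) arc (180:0:.5);
\draw (10.7,1.6) node {to $\alpha$};
\draw (10.7,.8) node {roots};
\filldraw[fill=white!85!blue] (0,-.8) rectangle (13,0);
\filldraw[fill=white!85!blue] (0,2) rectangle (13,2.8);
\draw (6.5,-.4) node {$W_-$};
\draw (6.5,2.4) node {$W_+$};
\end{tikzpicture}\end{center}
\caption{Part of the knot $K_S$ in the layer $S^2 \times [0,1]$.  Each close
    pair of vertical lines comes from a post.  The hook shown has a one-letter
    word.}
\label{f:layer} \end{figure*}

A \emph{monotone circuit} is a list of gates $1,\dots,m-1$.  Each gate is one
of the constants true and false, or is the AND or the OR of two distinct
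earlier gates.  The last gate is the output.  Computing the output is
$\Poly$-complete \cite{Goldschlager:monotone}, so it suffices to reduce from
this problem.

We add one more index $m$, and we assign to each index $v$ a word $w_v$ in the
free group on $x_1,\dots,x_m$.  Let $w_m = x_{m-1}$, and for $v < m$, let
\[ w_v = \begin{cases} 1 & \text{if $v$ is the constant true,} \\
    x_m & \text{if $v$ is the constant false,} \\
    [x_ax_b,x_m] & \text{if $v$ is $a$ AND $b$,} \\
    [[x_a,x_b],x_m] & \text{if $v$ is $a$ OR $b$.} \end{cases} \]
Note that $x_v$ never occurs in $w_v$.  Given a set of indices $S$, let $w_v|S$
be the result of deleting the letters whose indices are not in $S$.  We say
that $v \in S$ is \emph{loose} in $S$ if $w_v|S = 1$.  We say that $S$ is
\emph{stuck} if it contains $m$ and has no loose elements.

\begin{lemma} Starting from $\{1,\dots,m\}$ and deleting one loose index at a
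time, we can reach the empty set if the output is true, and a stuck set if the
output is false.
\label{l:words} \end{lemma}

\begin{proof} We first delete the true gates in increasing order.  Each is
loose when its turn comes, because a true AND gate has lost both of its inputs
and a true OR gate has lost at least one.  If the output is true, then $m$ is
now loose, and after we delete $m$, every remaining index is loose.  If the
output is false, then $S$ consists of $m$ and the false gates.  A false AND
gate has an input in $S$, a false OR gate has both inputs in $S$, and $m-1 \in
S$.  Thus $w_v|S \ne 1$ for all $v \in S$.
\end{proof}

To treat both theorems together, let $J$ be a knot in $Y$.  We write
\[ Y = W_- \cup (S^2 \times [0,1]) \cup W_+, \]
where $W_-$ is a ball attached to the bottom sphere $S^2 \times \{0\}$.  We
call the middle part the \emph{layer}.  We position $J$ so that it meets $W_+$
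in an arc $\alpha$, and meets the complementary ball in an unknotted arc.

Choose disjoint round disks $D_1,\dots,D_m,D_0$, centered in this order on a
line in $S^2 = \R^2 \cup \{\infty\}$, with the ends of $\alpha$ over the line
in $D_0$.  We will use disjoint arcs $\sigma_1,\dots,\sigma_m$ in $Y \setminus
\alpha$, called \emph{stems}.  The stem $\sigma_v$ runs from a \emph{root} in
$D_0 \times \{0\}$ to a \emph{tip} in $D_v \times \{0\}$.  It leaves both of
its ends into $W_-$, and otherwise it meets the layer only in vertical
segments, called \emph{posts}.  The roots, tips, and posts all lie over the
line, as follows:
\begin{enumerate}
\item For each letter $x_a$ that occurs in $w_v$, the stem $\sigma_a$ has one
post in $D_v$, to the left of the tip.  It also has one return post outside of
all of the disks.
\item The stem $\sigma_m$ has $2p$ more posts outside of the disks, where $p
\ge 1$ is a padding parameter.  One is to the left of everything else, and
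another is the rightmost post.
\item The roots are to the right of everything else, in the order $1,\dots,m$.
\end{enumerate}
Each stem visits its posts from left to right, using arcs that lie alternately
in $W_-$ and $W_+$.  It does not yet matter how these arcs are knotted.  We
will choose them in \Sec{s:tangles}.

We thicken each stem to a narrow band.  In the layer, the bands lie in the
vertical plane over the line.  For each set of indices $S$, we define a knot
$K_S \subset Y$ with three kinds of pieces; see \Fig{f:layer}.

First, $K_S$ contains $\alpha$ and both long sides of the band of each $v \in
S$.

Second, in the vertical plane over $D_0$, we join the neighboring corners of
consecutive bands in $S$ by semicircles.  We join the two outermost corners to
the ends of $\alpha$ by monotone arcs.  (If $S$ is empty, then we join the ends
of $\alpha$ to each other in this plane, so that $K_\emptyset = J$.)

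Third, for each $v \in S$, we join the left and right corners $t$ and $t'$ at
the tip of the band by a \emph{hook}.  Let $D'_v \subset D_v$ be a round disk
that contains $t$ and the cross sections of the bands at the posts in $D_v$,
but does not contain $t'$.  The complement of these cross sections in $D'_v$
has a free fundamental group based at $t$, whose standard generators we label
by the letters of $w_v$.  The hook climbs monotonically from $(t,0)$ to
$(t,\frac12)$ while its projection traces the loop $w_v$.  It then passes over
a small semicircle to $(t',\frac12)$, and drops straight down to $(t',0)$.

The knot that we actually construct is $K = K_{\{1,\dots,m\}}$.  The other
knots $K_S$ only appear in the proof.

\begin{lemma} If $v$ is loose in $S$, then $K_S$ is isotopic to $K_{S \setminus
\{v\}}$.
\label{l:loose} \end{lemma}

\begin{proof} The loop $w_v$ is null-homotopic in $D'_v$ minus the cross
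sections of the bands in $S$.  A null homotopy gives a level-preserving isotopy
that makes the climbing strand vertical.  The hook is then three sides of a
vertical strip that extends the band of $v$.  The extended band is an embedded
disk whose interior misses the knot, so we can push the hook along it back to
the root.  A small isotopy near the root yields $K_{S \setminus \{v\}}$.
\end{proof}

Thus $K$ is isotopic to $J$ if the output is true, and to $K_S$ with $S$ stuck
if the output is false.

\section{Excellent tangles}
\label{s:tangles}

We review some results of Myers, and we use them to route the stems.

A compact, connected, orientable 3-manifold with non-empty boundary is
\emph{excellent} if it is irreducible, $\del$-irreducible, and not a ball, and
if every properly embedded incompressible annulus or torus is parallel to the
boundary.  A \emph{tangle} is a finite set of disjoint, properly embedded arcs
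in a 3-manifold.  It is excellent if its exterior is.

\begin{theorem}[Myers {\cite[Thm.~1.1, Lem.~2.1]{Myers:excellent}},
{\cite[\S6]{Myers:planes}}] \leavevmode
\begin{enumerate}
\item If a compact, connected, orientable 3-manifold has no boundary spheres,
then every properly embedded arc in it is homotopic, relative to its endpoints,
to an excellent arc.
\item For every $k \ge 1$, there is a tangle of $k$ arcs in a ball such that
every non-empty subtangle is excellent.
\item Suppose that excellent manifolds $E_1$ and $E_2$ are glued along a
compact, connected subsurface $F$ of their boundaries, with $\chi(F) < 0$.  If
$F$ and the closure of $\del E_i \setminus F$ are incompressible in $E_i$ for
$i = 1,2$, then $E_1 \cup E_2$ is excellent.
\end{enumerate}
\label{th:myers} \end{theorem}

\begin{lemma} Let $B_1$ and $B_2$ be 3-manifolds, each bounded by one sphere,
that meet in a disk $\Delta$.  Suppose that a tangle in $B_1 \cup B_2$ meets
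each $B_i$ in an excellent tangle, meets $\Delta$ at least twice, and meets
each $\del B_i \setminus \Delta$ at least once.  Then it is excellent.
\label{l:glue} \end{lemma}

\begin{proof} Let $E_i$ be the exterior in $B_i$, and let $F$ be $\Delta$ with
its holes, so that $\chi(F) < 0$.  The meridian of an arc does not separate
$\del E_i$, so it does not lie in a disk in $\del E_i$.  The curve $\del
\Delta$ has a meridian on each side, so it does not bound a disk in $\del E_i$
either.  Thus $F$ and its complement are $\pi_1$-injective in $\del E_i$, and
therefore in $E_i$.  Part 3 of \Thm{th:myers} applies.
\end{proof}

\begin{proposition} We can route the stems so that for every $S$ that contains
$m$, the arc $\alpha$ and the stems in $S$ form excellent tangles in both $W_-$
and $W_+$.  The routing is an array of $O((m+p)^2)$ tiles, taken from a finite
list that depends only on $(Y,J)$, and it can be computed in logarithmic space.
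\label{p:route} \end{proposition}

\begin{proof} We model $W_-$ as a rectangular wall of cubes, one cube thick,
that hangs below the layer.  It has one column for each root, tip, or post, and
one row for each arc that we need.  Each arc descends its first column to its
own row, travels along that row, and ascends its second column.  The first and
last columns belong to $\sigma_m$.  We give the arc that starts in the first
column an extra detour.  It snakes through all of the rows and returns, and
then it snakes through all of the columns and returns.  Now $\sigma_m$ crosses
every interior face of the wall at least twice, while each cube is visited a
bounded number of times in total.

In a cube that is visited $k$ times, we place the tangle from part 2 of
\Thm{th:myers}, using a homeomorphism that takes its endpoints to the required
places.  Only finitely many kinds of cube arise.  To find the kind at a given
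position, we only need to count and compare positions in the circuit, which
takes logarithmic space.

Suppose that $m \in S$.  Then the stems in $S$ form an excellent tangle in each
cube.  We use \Lem{l:glue} to assemble each column one cube at a time.  The
lemma applies because $\sigma_m$ also crosses a side face of every cube.  We
then use the lemma to assemble the columns from left to right.  It applies
because $\sigma_m$ crosses both sides of each middle column, and has an
endpoint at the top of the first and last columns.

We build $W_+$ in the same way from a wall above the layer, whose columns
extend from the leftmost post to the rightmost post.  We attach one extra tile
to a face on its right side.  This tile is $Y$ minus a ball, and it contains
$\alpha$, with both ends facing the layer.  We extend the detour of $\sigma_m$
so that it visits the extra tile once.  Part 1 of \Thm{th:myers}, applied to
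the exterior of $\alpha$, lets us choose this visit so that it forms an
excellent tangle with $\alpha$.  One more use of \Lem{l:glue} finishes the
proof.
\end{proof}

\section{Proof of Theorems~\ref{th:main} and \ref{th:knot}}

We will use Thurston's hyperbolization theorem for Haken manifolds
\cite{Thurston:kleinian} and three estimates.  In all three, $X$ is a compact,
orientable 3-manifold bounded by a torus, and its interior is hyperbolic with
finite volume.  The length $\ell$ of a slope is measured on the maximal cusp,
where every slope has length at least $1$.

\begin{theorem}[Agol-Storm-Thurston {\cite[\S9]{AST:volumes}}] If one of the
pieces obtained by cutting $X$ along a closed, incompressible surface is an
excellent manifold $E$, then $\Vol(X) \ge -v_8\chi(E)$.  Here $v_8 > 3.6$ is
the volume of a regular ideal octahedron.
\label{th:ast} \end{theorem}

\begin{theorem}[Agol \cite{Agol:bounds}, Lackenby \cite{Lackenby:word}] If $F
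\subset X$ is an orientable, incompressible, $\del$-incompressible surface with
$\chi(F) < 0$, then the slopes of the components of $\del F$ have total length
at most $6|\chi(F)|$.
\label{th:length} \end{theorem}

\begin{theorem}[Futer-Kalfagianni-Purcell \cite{FKP:filling}] The Dehn filling
of $X$ along a slope of length $\ell > 2\pi$ is hyperbolic, with volume at least
$(1-(2\pi/\ell)^2)^{3/2}\Vol(X)$.
\label{th:fill} \end{theorem}

Fix a stuck set $S$, route the stems as in \Prop{p:route}, and let $X$ be the
exterior of $K_S$.  We ignore the stems that are not in $S$.  Our goal is to
show that $X$ is hyperbolic.

Each arc of a stem in $W_\pm$ has a tubular neighborhood that contains its
band.  We also choose a tube around $\alpha$, thicker than the neighborhood of
$K_S$ that we removed.  Let $E_\pm$ be $W_\pm$ minus these tubes.  Then $E_\pm$
is excellent, and its boundary is a connected surface of genus at least 2.  We
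have a decomposition
\[ X = E_- \cup R \cup E_+, \]
where $R$ is the part of $X$ in the layer and the tubes.

Let $Z$ be the part of $X$ in the layer.  Each tube meets $Z$ in two surfaces,
one at each end, which we call \emph{ports}.  The two ports of $\alpha$ are
annuli.  Every other port is a pair of pants, bounded by two meridians of $K_S$
and an outer curve, its \emph{rim}.  A \emph{port curve} is an isotopy class of
essential simple closed curves in a port; each one is a meridian or a rim.
Since each tube meets $X$ in a product, we can regard $R$ as $Z$ with its ports
glued in pairs.  Let $Q \subset R$ be the image of the ports.  Let $\Sigma_-$
and $\Sigma_+$ be what remains of the bottom and top punctured spheres of $Z$
when the ports are removed.

\begin{lemma} The manifold $Z$ is a handlebody, and:
\begin{enumerate}
\item The top punctured sphere and the surface $\Sigma_-$ are both
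$\pi_1$-injective in $Z$.
\item Each port curve is non-trivial in $\pi_1(Z)$ and is not a proper power.
\item If two distinct port curves are freely homotopic in $Z$, ignoring
orientation, then they are the meridians at the two ends of an arc of $K_S$ in
the layer, or the rims at the two ends of a post.
\end{enumerate}
\label{l:layer} \end{lemma}

\begin{proof} Each arc of $K_S$ in the layer either runs monotonically from
bottom to top, or has both ends at the bottom and one maximum.  So $Z$ is a
collar of the top punctured sphere, with a 1-handle for each maximum.  Thus it
is a handlebody and the top punctured sphere is $\pi_1$-injective.

Dually, $\pi_1(Z)$ is the group of the bottom punctured sphere, with a relation
for each maximum.  The punctures lie on a line.  We use the standard loops
around them, whose product from left to right is $1$.  Each bottom rim is the
product of two consecutive loops.  Let $h_j$ be the rim at the bottom of the
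$j$th post.

For $v \in S$, let $z_v$ and $z'_v$ be the loops around the corners $t$ and
$t'$ of its tip.  Let $H_v$ be the free group on the rims $h_j$ of the posts in
$D_v$, and let $G_v = H_v * \langle z_v \rangle$.  The climbing strand of the
hook is a point-pushing braid, supported in $D'_v$ away from the ports of the
posts.  So this braid fixes $z'_v$ and takes $z_v$ to $u_vz_vu_v^{-1}$ for some
$u_v \in G_v$.  If we kill $z_v$, then $u_v$ becomes the class of the loop
along which the point is pushed, or its inverse.  This class is $w_v|S$, which
is non-trivial because $S$ is stuck.  Thus $u_v$ is not a power of $z_v$.  The
relation from the hook is $u_vz_vu_v^{-1}z'_v = 1$.  It eliminates $z'_v$, and
it shows that the rim at the tip is
\[ c_v = z_vz'_v = z_vu_vz_v^{-1}u_v^{-1}, \]
a non-trivial element of $G_v$.

Let $k = |S|$.  The relations from the semicircles say that the $2k$ loops at
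the roots have the form
\[ y_0,\ y_1^{-1},\ y_1,\ y_2^{-1},\ \dots,\ y_{k-1},\ y_k^{-1}. \]
So the rims at the roots are $d_i = y_{i-1}y_i^{-1}$ for $1 \le i \le k$.  We
use the relation of the sphere to eliminate $y_k$.  Then $\pi_1(Z)$ has a free
basis consisting of all $h_j$, one meridian at each post, all $z_v$, and
$y_0,d_1,\dots,d_{k-1}$.  In particular, the groups $G_v$ are spanned by
disjoint parts of this basis.

Meanwhile $\pi_1(\Sigma_-)$ is free on all $h_j$, all $c_v$, and
$d_1,\dots,d_{k-1}$.  To finish part 1, it is thus enough to show that $c_v$
and the basis of $H_v$ freely generate a subgroup $A$ of $G_v$.  The element
$c_v$ is non-trivial, but it dies when we kill $z_v$, so it is not in $H_v$.
By the Kurosh subgroup theorem, $H_v$ is then a proper free factor of $A$.
Therefore the rank of $A$ equals the number of its given generators, and they
are a basis.

Each $c_v$ is a non-trivial commutator in a free group, so it is not a proper
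power \cite{Schutzenberger:libre}.  Two different elements $c_v$ lie in
different factors of a free product, so they are not conjugate, even up to
inversion.

We use homology for the rest.  The group $H_1(Z)$ has one generator for each
arc of $K_S$ in the layer.  It has one relation, a signed sum of all of the
arcs that reach the top.  There are at least six of these, two that lead to
$\alpha$ and two for each post of $\sigma_m$.  The curves $c_v$ are
null-homologous.  Every other port curve is a signed sum of one generator or of
two distinct generators, so it is primitive.  A linear relation between two of
them involves at most four generators.  Hence they agree up to sign only when
they encircle the same arcs, which happens only in the cases listed in part 3.
\end{proof}

\begin{lemma} The manifold $R$ is irreducible, the surfaces $\del E_\pm$ are
incompressible in $R$, and every incompressible torus in $R$ is parallel to
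$\del X$.
\label{l:middle} \end{lemma}

\begin{proof} The ports are incompressible in $Z$ by part 2 of \Lem{l:layer}.
Since $Z$ is irreducible, $Q$ is incompressible and $R$ is irreducible.

Suppose that $\del E_\pm$ has a compressing disk in $R$, and choose one that
meets $Q$ in as few components as possible.  By the usual cut-and-paste
argument, every component is an arc that is essential in $Q$.  There is at
least one, because $\Sigma_\pm$ is incompressible in $Z$.  The ends of these
arcs are not on $\del X$.  So each arc lies in a pair of pants, has both ends
on the rim, and separates the two meridians.

An outermost arc cuts off a disk $\Delta \subset Z$.  Its boundary lies in the
top or bottom punctured sphere, separates the two punctures of one port, and
misses all other ports.  This is impossible at the top, because that punctured
sphere is incompressible.  At the bottom, every port has two punctures, so
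$\del \Delta$ bounds a disk in $S^2 \times \{0\}$ that meets $K_S$ an odd
number of times.  Its union with $\Delta$ is a sphere in the ball $Y \setminus
W_+$ that the closed curve $K_S$ crosses an odd number of times.  This is also
impossible.  Thus $\del E_\pm$ is incompressible.

For tori, we use a standard fact.  Let $A$ be a properly embedded annulus in a
handlebody, whose core is non-trivial and not a proper power.  If $\del A$
bounds an annulus $A'$ in the boundary of the handlebody, then $A$ is parallel
to $A'$.  Indeed, the torus $A \cup A'$ is compressible and does not lie in a
ball, so it bounds a solid torus.  The core of $A$ must go once around that
solid torus.

Let $T \subset R$ be an incompressible torus, isotoped to meet $Q$ minimally.
It must meet $Q$, because $Z$ is a handlebody.  So $Q$ cuts $T$ into annuli in
$Z$ that end on port curves.  No annulus has both ends on the same port curve.
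Otherwise, by the fact above, it would be parallel into the port and we could
reduce $T \cap Q$.  Thus each annulus joins one of the pairs in part 3 of
\Lem{l:layer}.

Suppose that $T$ meets some component of $Q$ in a rim, and suppose that this
component lies on the stem $\sigma_v$.  Among all such components on
$\sigma_v$, take the one nearest to the tip, and consider the annulus of $T$
that leaves the rim in the direction of the tip.  The annulus cannot begin at
the port of the tip itself, because $c_v$ is not in any pair.  So it begins at
one end of a post, and it ends at the rim at the other end of that post.  This
rim is nearer to the tip, a contradiction.

Therefore each annulus of $T$ joins the meridians at the two ends of an arc of
$K_S$ in the layer.  By the same fact, it is parallel to the annulus of $\del
X$ around that arc.  Consecutive arcs of $K_S$ are surrounded by the same
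number of these annuli, and the innermost ones fit together to form a torus
parallel to $\del X$.  Since $T$ is connected, it is this torus.
\end{proof}

\begin{proposition} If $S$ is stuck, then $X$ is hyperbolic and $\Vol(X) > 3p$.
\label{p:hyper} \end{proposition}

\begin{proof} The three pieces $E_-$, $R$, and $E_+$ are irreducible, and the
surfaces $\del E_\pm$ are incompressible on both sides.  So $X$ is irreducible
and these surfaces are incompressible in $X$.  Since $E_\pm$ has no essential
annuli, an incompressible torus in $X$ can be isotoped into one piece.  That
piece cannot be $E_\pm$, so the torus is parallel to $\del X$ by
\Lem{l:middle}.  Finally $X$ is not Seifert fibered, because it has boundary
and contains a closed, incompressible surface of genus at least 2.  By
Thurston's theorem, $X$ is hyperbolic.

The stem $\sigma_m$ has at least $p+1$ arcs in $W_-$, so $\chi(E_-) \le -p$.
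The volume bound follows from \Thm{th:ast}.
\end{proof}

To complete the proof of \Thm{th:knot}, let $Y = S^3$.  We fix $p$ to be larger
than the volume of $J$ if $J$ is hyperbolic, and we let $p=1$ otherwise.  We
choose once and for all a diagram for each tile in \Prop{p:route}, with its
stems doubled.  We do the same for the finitely many kinds of hook and for the
other pieces of the layer.  Placing these side by side produces a diagram of
$K$ with $O((m+p)^2)$ crossings, in logarithmic space.  If the output of the
circuit is true, then $K$ is isotopic to $J$ by Lemmas~\ref{l:words} and
\ref{l:loose}.  If it is false, then the same lemmas and \Prop{p:hyper} show
that $K$ is hyperbolic and is not $J$.

To complete the proof of \Thm{th:main}, let $J$ be the boundary of a disk in
$Y$.  We will perform Dehn surgery on $K$, for which we need an explicit
longitude $\lambda$.  We push the sides of each band into that band.  We push
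$\alpha$ and the arcs over $D_0$ into the disk formed by a half-disk for
$\alpha$ and the adjoining part of the vertical plane.  On each hook, we
continue with a constant horizontal offset along each of its two strands, and
an inward offset on its semicircle.

We claim that $\lambda$ is null-homologous in the exterior of $K$.  Whatever
the circuit does, we can straighten every hook by passing its climbing strand
through bands.  The two sides of a band have opposite orientations.  So each
pass is a pair of crossing changes of opposite sign, which preserves the
linking number of $K$ and $\lambda$.  We can then withdraw all of the bands,
which leaves $J$ with the framing given by its disk.  Thus $K$ is
null-homologous and has linking number $0$ with $\lambda$, as claimed.

Let $\mu$ be the meridian of $K$.  Let $r$ be the number of arcs in $W_+$,
counting $\alpha$ and the arcs of all $m$ stems.  We define $M$ to be the
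surgery on $K$ with slope
\[ \mu + q\lambda, \qquad q = 6r+13. \]
Then $M$ has the homology of $Y$.  If the output is true, then $K$ bounds a
disk, and so $M \cong Y$.

If the output is false, then the exterior of $K$ is the manifold $X$ of
\Prop{p:hyper}.  Remove the annulus around $\alpha$ from $\del E_+$, and extend
the remainder to $\del X$ along the two ports of $\alpha$.  The result is an
incompressible surface $F$, bounded by two meridians, with $-2r < \chi(F) < 0$.
It is $\del$-incompressible, because $X$ is irreducible, $\del X$ is a torus,
and $F$ is not an annulus.  \Thm{th:length} gives $\ell(\mu) < 6r$, and
therefore
\[ \ell(\mu+q\lambda) \ge q\,\ell(\lambda) - \ell(\mu) > 13 > 4\pi. \]
By \Thm{th:fill}, $M$ is hyperbolic, and
\[ \Vol(M) > (3/4)^{3/2} \cdot 3p > p. \]
We fix $p > \Vol(Y)$ if $Y$ is hyperbolic, and we let $p=1$ otherwise.  Then $M
\not\cong Y$.  When $Y$ is hyperbolic, a larger $p$ separates the two volumes by
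any desired constant factor.

It remains to triangulate $M$ in logarithmic space.  We regard $Y$ as a box of
cubical tiles with its boundary coned off, in which one cube is replaced by the
extra tile.  We fix compatible cellulations of the finitely many tiles, so that
a neighborhood of $K$ is a cyclic stack of some number $a$ of triangular
prisms, and $\lambda$ is an edge path along them.  The boundary of this
neighborhood is a square grid.  One layer of $O(a)$ cells shears the strip next
to $\lambda$ by one unit, so $qa$ such layers realize $q$ Dehn twists along
$\lambda$.  We insert these layers between the neighborhood and its complement,
and we subdivide the result into tetrahedra.  We can orient $K$ and number its
prisms by walking along it with a counter, so the whole construction takes
logarithmic space.

\begin{thebibliography}{99}

\bibitem{Agol:bounds} I. Agol, \emph{Bounds on exceptional Dehn filling},
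Geom. Topol. \textbf{4} (2000), 431--449.

\bibitem{AST:volumes} I. Agol, P. A. Storm, and W. P. Thurston, \emph{Lower
bounds on volumes of hyperbolic Haken 3-manifolds}, with an appendix by N.
Dunfield, J. Amer. Math. Soc. \textbf{20} (2007), 1053--1077.

\bibitem{BS:riemann} J. A. Baldwin and S. Sivek, \emph{3-manifold decision
problems and Riemann hypotheses}, arXiv:2611.06705.

\bibitem{Berkowitz:det} S. J. Berkowitz, \emph{On computing the determinant in
small parallel time using a small number of processors}, Inform. Process.
Lett. \textbf{18} (1984), 147--150.

\bibitem{Debrunner:zerfall} H. Debrunner, \emph{\"Uber den Zerfall von
Verkettungen}, Math. Z. \textbf{85} (1964), 154--168.

\bibitem{DDMMRP:picture} E. D. Demaine, M. L. Demaine, Y. N. Minsky, J. S. B.
Mitchell, R. L. Rivest, and M. P\u{a}tra\c{s}cu, \emph{Picture-hanging
puzzles}, Theory Comput. Syst. \textbf{54} (2014), 531--550.

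\bibitem{FKP:filling} D. Futer, E. Kalfagianni, and J. S. Purcell, \emph{Dehn
filling, volume, and the Jones polynomial}, J. Differential Geom. \textbf{78}
(2008), 429--464.

\bibitem{Goldschlager:monotone} L. M. Goldschlager, \emph{The monotone and
planar circuit value problems are log space complete for P}, SIGACT News
\textbf{9} (1977), no.~2, 25--29.

\bibitem{GHR:limits} R. Greenlaw, H. J. Hoover, and W. L. Ruzzo, \emph{Limits
to parallel computation: P-completeness theory}, Oxford University Press, 1995.

\bibitem{HLP:complexity} J. Hass, J. C. Lagarias, and N. Pippenger, \emph{The
computational complexity of knot and link problems}, J. ACM \textbf{46} (1999),
185--211.

\bibitem{Ivanov:complexity} S. V. Ivanov, \emph{The computational complexity of
basic decision problems in 3-dimensional topology}, Geom. Dedicata \textbf{131}
(2008), 1--26.

\bibitem{Kanenobu:brunnian} T. Kanenobu, \emph{Hyperbolic links with Brunnian
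properties}, J. Math. Soc. Japan \textbf{38} (1986), 295--308.

\bibitem{K:knottedness} G. Kuperberg, \emph{Knottedness is in NP, modulo GRH},
Adv. Math. \textbf{256} (2014), 493--506.

\bibitem{K:lens} G. Kuperberg, \emph{Identifying lens spaces in polynomial
time}, Algebr. Geom. Topol. \textbf{18} (2018), 767--778.

\bibitem{KS:zombies} G. Kuperberg and E. Samperton, \emph{Computational
complexity and 3-manifolds and zombies}, Geom. Topol. \textbf{22} (2018),
3623--3670.

\bibitem{Lackenby:word} M. Lackenby, \emph{Word hyperbolic Dehn surgery},
Invent. Math. \textbf{140} (2000), 243--282.

\bibitem{Lackenby:hard} M. Lackenby, \emph{Some conditionally hard problems on
links and 3-manifolds}, Discrete Comput. Geom. \textbf{58} (2017), 580--595.

\bibitem{Lackenby:norm} M. Lackenby, \emph{The efficient certification of
knottedness and Thurston norm}, Adv. Math. \textbf{387} (2021), 107796,
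arXiv:1604.00290.

\bibitem{LS:elliptic} M. Lackenby and S. Schleimer, \emph{Recognising elliptic
manifolds}, arXiv:2205.08802.

\bibitem{MRST:unbearable} A. de Mesmay, Y. Rieck, E. Sedgwick, and M. Tancer,
\emph{The unbearable hardness of unknotting}, Adv. Math. \textbf{381} (2021),
107648.

\bibitem{Myers:cobordisms} R. Myers, \emph{Homology cobordisms, link
concordances, and hyperbolic 3-manifolds}, Trans. Amer. Math. Soc. \textbf{278}
(1983), 271--288.

\bibitem{Myers:excellent} R. Myers, \emph{Excellent 1-manifolds in compact
3-manifolds}, Topology Appl. \textbf{49} (1993), 115--127.

\bibitem{Myers:planes} R. Myers, \emph{Attaching boundary planes to irreducible
open 3-manifolds}, Quart. J. Math. Oxford Ser. (2) \textbf{48} (1997),
363--404.

\bibitem{Schleimer:sphere} S. Schleimer, \emph{Sphere recognition lies in NP},
Proc. Sympos. Pure Math. \textbf{82} (2011), 183--213, arXiv:math/0407047.

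\bibitem{Schutzenberger:libre} M.-P. Sch\"utzenberger, \emph{Sur l'\'equation
$a^{2+n} = b^{2+m}c^{2+p}$ dans un groupe libre}, C. R. Acad. Sci. Paris
\textbf{248} (1959), 2435--2436.

\bibitem{Thurston:kleinian} W. P. Thurston, \emph{Three-dimensional manifolds,
Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. (N.S.)
\textbf{6} (1982), 357--381.

\bibitem{TT:moving} S. Tillmann and A. Tsvietkova, \emph{Moving between
3-manifold triangulations is NP-hard}, arXiv:2606.14413.

\end{thebibliography}

\end{document}
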